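\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}
\title[Stability near a node and the Thomas--Yau conjecture]{Stability near a node and the failure of the Thomas--Yau conjecture on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a K3 surface with a Ricci-flat K\"ahler metric. Thomas--Yau conjectured that the mean curvature flow of a Lagrangian exists for all time and converges if its phase variation or its area is too small for it to split as a connected sum. We show that the conjecture fails on K3 surfaces in every positive genus. Our examples are embedded, are Hamiltonian isotopic to special Lagrangians, and have arbitrarily small phase variation. They come from a sharp stability criterion for special Lagrangians close to a nodal one, stated in terms of the heat equation on the normalization.
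\end{abstract}
\maketitle

\section{Introduction}

Let $(X,J,\omega,\Omega)$ be a compact Calabi--Yau surface with $\Omega\wedge\bar\Omega=2\omega^2$, and let $L$ be a closed oriented Lagrangian surface in $X$. We call $L$ graded if
\[
\Omega|_L=e^{i\theta}dA
\]
for a real function $\theta$, the phase. It is special Lagrangian if $\theta$ is constant. We write $Z(L)=\int_L\Omega$. When $Z(L)\ne0$, the cohomological phase $\phi(L)$ is a real lift of $\arg Z(L)$.

Mean curvature flow preserves the Lagrangian condition \cite{Sm}, and special Lagrangians are stationary. Thomas--Yau proposed the following condition for this flow (the Lagrangian MCF) to converge.

\begin{defn}
A graded Lagrangian $L$ with $\phi(L)=0$ is flow stable if one of the following conditions holds for all graded connected sums $L_1\#L_2$ that are Hamiltonian isotopic to $L$:
\begin{enumerate}
\item[(a)] the closed interval with endpoints $\phi(L_1)$, $\phi(L_2)$ is not contained in $(\inf_L\theta,\sup_L\theta)$;
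\item[(b)] $\Area(L)\le |Z(L_1)|+|Z(L_2)|$.
\end{enumerate}
As in \cite{TY}, the summands are understood to have phases, so $Z(L_i)\neq0$.
\end{defn}

\begin{conj}[\cite{TY}, Conjecture 7.3]\label{conj}
The Lagrangian MCF of a flow stable Lagrangian exists for all time and converges to a special Lagrangian in its Hamiltonian isotopy class.
\end{conj}

Neves showed that some hypothesis is needed.

\begin{thm}[\cite{N2}]
Every embedded Lagrangian in a compact Calabi--Yau surface is Hamiltonian isotopic to one whose flow becomes singular in finite time.
\end{thm}

These examples have large phase variation and leave Conjecture \ref{conj} open. There is evidence for the conjecture in dimension two. Lotay--Oliveira \cite{LO1} proved a circle-invariant version in Gibbons--Hawking spaces. Without symmetry, Lotay--Schulze--Sz\'ekelyhidi \cite{LSS} proved that a sphere which is stable in the sense of Thomas--Yau cannot develop a first singularity whose tangent flow is a pair of transverse planes.

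On the other hand, Joyce \cite{J} expected singularities even for stable objects with small phase variation, and proposed a flow with surgeries. Neck pinches were constructed in noncompact spaces by Neves \cite{N1} and Lotay--Oliveira \cite{LO2}, and with small phase variation in $\C^n$, $n\ge3$, by Stolarski--Su \cite{SS}. Closest to our setting, Sz\'ekelyhidi \cite{Sz} constructed neck pinches in compact Calabi--Yau surfaces that persist under perturbation. To our knowledge, none of these examples has been shown to be flow stable.

We disprove Conjecture \ref{conj} in dimension two. Let $\beta$ be a primitive integral class on a K3 surface. If $[\omega]$ is very general among the classes orthogonal to $\beta$, then
\begin{equation}\label{generic}
\{\alpha\in H_2(X,\Z):\ [\omega]\cdot\alpha=0\}=\Z\beta .
\end{equation}
A connected embedded Lagrangian in the class $\beta$ has genus $1+\beta^2/2$. If $\beta^2=0$, then $\beta$ is the fibre class of a special Lagrangian fibration whose singular fibres are nodal or cuspidal.

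\begin{thm}\label{thm-TY}
Let $(X,J,\omega,\Omega)$ be a K3 surface satisfying \eqref{generic} with $\beta\ne0$ and $\beta^2\ge0$. Normalize $\Omega$ so that $Z(\beta)>0$. If $\beta^2=0$, assume that some singular fibre is nodal. Then for every $\delta>0$ there is a connected embedded graded Lagrangian $L$ in the class $\beta$ such that
\begin{enumerate}
\item $|\theta|<\delta$, and $L$ satisfies both {\rm(a)} and {\rm(b)};
\item $L$ is Hamiltonian isotopic to a smooth embedded special Lagrangian;
\item the Lagrangian MCF of $L$ becomes singular before time $\delta$.
\end{enumerate}
\end{thm}

We obtain this theorem by studying the stability of stationary points. A fixed smooth special Lagrangian is stable under small Hamiltonian perturbations, by H.~Li \cite{Li}. Our question is motivated by the mirror statement, due to Han--Jin.

\begin{thm}[\cite{HJ}]
Let $\hat h$ be a deformed Hermitian--Yang--Mills metric on a line bundle over a compact K\"ahler manifold. If $\|D^2u_0\|_{L^\infty}$ is small, then the line bundle mean curvature flow from $e^{-u_0}\hat h$ exists for all time and converges exponentially to a constant multiple of $\hat h$.
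\end{thm}

We ask what remains of stability when the stationary point degenerates. Let $I$ be the complex structure on $X$ with K\"ahler form $\Re\Omega$ and holomorphic form
\[
\Psi=\omega-i\Im\Omega .
\]
The $I$-holomorphic curves are the special Lagrangians of phase zero. Let $N=\{s_0=0\}$ be an irreducible $I$-holomorphic curve whose only singularity is an ordinary node $p$. Suppose that $\mathcal O(N)$ has a section $s_1$ with $s_1(p)\neq0$, and put
\[
S_c=\{s_0=cs_1\}.
\]
We choose $I$-holomorphic coordinates $(z,w)$ centred at $p$, and scale $s_1$, so that
\begin{equation}\label{coords}
\Psi=dz\wedge dw,\qquad s_0/s_1=zw\,e(z,w),\qquad e(0,0)=1 .
\end{equation}
Let $\tilde N$ be the normalization with its induced metric. Let $p_+,p_-\in\tilde N$ be the preimages of $p$ on the branches $\{w=0\}$ and $\{z=0\}$ respectively.

Fix $f\in C^\infty(X)$ vanishing near $p$, and let $\Phi_\eps$ be the time $\eps$ flow of the Hamiltonian field $J\nabla f$. For $\gamma\in\C^*$ and small $\eps>0$ define
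\[
\ell^2=\frac{\eps}{\log(1/\eps)},\qquad L(\gamma,\eps)=\Phi_\eps(S_{\gamma\ell^2}).
\]
Let $T_*(\gamma,\eps)$ be the maximal time of smooth existence of the Lagrangian MCF from $L(\gamma,\eps)$. Finally, set
\[
v(\cdot,t)=e^{t\Delta_{\tilde N}}f,\qquad D(t)=v(p_+,t)-v(p_-,t).
\]
The function $D$ is continuous on $[0,\infty]$, and $D(0)=D(\infty)=0$.

\begin{thm}\label{thm-main}
Let $X$ be a compact Calabi--Yau surface, and let $N$ and $f$ be as above.
\begin{enumerate}
\item Let $T\in(0,\infty]$ and let $K\subset\C^*$ be compact. Suppose that $\gamma+D(t)\ne0$ for all $\gamma\in K$ and $t\in[0,T]$. Then for small $\eps$ and all $\gamma\in K$, the flow from $L(\gamma,\eps)$ stays smooth and embedded up to time $T$. If $T=\infty$, it converges exponentially in $C^\infty$ to an embedded special Lagrangian in its Hamiltonian isotopy class.
\item Let $\gamma$ be real, with $\gamma\,(\gamma+D(T))<0$ for some $T<\infty$. Then for every $\eta>0$ and all small $\eps$, there is $b\in[-\eta,\eta]$ with $T_*(\gamma+ib,\eps)\le T$.
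\end{enumerate}
\end{thm}

\begin{rem}
The set $-D([0,\infty])$ is a compact real interval. Part (1) applies to every $\gamma$ outside it, and part (2) to every nonzero interior point. In this sense the criterion is sharp. If $\gamma+D$ changes sign at its first zero $t_0$, the two parts give $\gamma_\eps\to\gamma$ with $T_*(\gamma_\eps,\eps)\to t_0$. We do not determine the type of the singularity. The examples are consistent with the existence conjecture of Thomas and with Joyce's flow with surgeries.
\end{rem}

As in \cite{HJ}, smallness of the Hessian of the potential persists along the flow, while the heat equation for the phase gives exponential decay. Here the geometry is not uniformly bounded. We therefore prove the persistence by a blow-up argument and White's regularity theorem, in place of their auxiliary function and Calabi-type estimate. It holds down to distance $O(\ell)$ from $p$. At that scale the flow follows the curves $S_c$ with $c=(\gamma+D(t))\ell^2$. The role of the phase difference in driving a neck is known from \cite{N1,J,STW}. To force a singularity, we arrange that $c$ winds once around $0$ along the boundary of a rectangle of flows. If all these flows were smooth, the Picard--Lefschetz monodromy would be trivial.

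Section \ref{sec-pre} contains notation and a regularity lemma. In Section \ref{sec-phase} we estimate the phase, and in Section \ref{sec-hess} we show that the Hessian stays small outside the neck. Section \ref{sec-long} determines the motion of the neck and proves the first part of Theorem \ref{thm-main}. The second part and Theorem \ref{thm-TY} are proved in Section \ref{sec-sing}.

\section{Preliminaries}\label{sec-pre}

To obtain \eqref{coords}, start from coordinates with $N=\{zw=0\}$ and $\Psi=m\,dz\wedge dw$. Then replace $w$ by $\int_0^wm(z,\xi)\,d\xi$. We write $|x|=\max(|z|,|w|)$ for $x=(z,w)$. Fix $r_0>0$ so that $P=\{|x|<3r_0\}$ is relatively compact in the chart and $f=0$ on $P$.

For small $c\ne0$, the curve $S_c$ is smooth. It is obtained from $\tilde N$ by replacing two discs with an annulus. Since $\tilde N$ is connected, the core $\nu$ of the annulus does not separate $S_c$. By the Picard--Lefschetz formula, the monodromy around $c=0$ acts on $H_1(S_c,\Z)$ by
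\begin{equation}\label{PL}
\alpha\mapsto\alpha\pm(\alpha\cdot\nu)\nu ,
\end{equation}
which is not the identity.

All flows are flows of immersions. We write $H$ for the mean curvature vector and $A$ for the second fundamental form. We use the standard identities (see \cite{TY})
\begin{equation}\label{basic}
H=J\nabla\theta,\qquad \partial_t\theta=\Delta\theta,\qquad \partial_t\,dA=-|H|^2dA .
\end{equation}
Thus $\sup|\theta|$ does not increase along a closed flow, and
\begin{equation}\label{energy}
2\int_{t_0}^{t_1}\!\!\int_{L_t}|H|^2\le\int_{L_{t_0}}\theta^2 .
\end{equation}
If $V$ is the velocity of any parametrization of the flow, then
\begin{equation}\label{forms}
(\iota_V\omega)|_{L_t}=-d\theta,\qquad \Re\Omega|_{L_t}=\cos\theta\,dA,\qquad \Psi|_{L_t}=-i\sin\theta\,dA .
\end{equation}

Embed $X$ isometrically in a Euclidean space. The flow becomes a mean curvature flow with a bounded forcing term. Huisken's monotonicity formula \cite{Hu}, weighted by the subsolution $\theta^2$, gives
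\begin{equation}\label{meanvalue}
\sup_{L_t}\theta^2\le C_0\int_{L_{t-1}}\theta^2,\qquad C_0=C_0(X).
\end{equation}

We need two regularity theorems. White's theorem \cite{W} says that if the Gaussian density ratios of a smooth proper flow are at most $1+\eps_0$ in an open set of space-time, then $A$ and its derivatives satisfy interior bounds there. Here $\eps_0>0$ is a dimensional constant. The pseudolocality theorem of Chen--Yin \cite{CY} says that if the initial surface is a single graph through the centre of a small ball of radius $r$, with $|A|\le1/r$, then $|A|\le C/r$ in the concentric ball of radius $r/C$ for $t\le r^2/C^2$, as long as the flow is smooth.

\begin{lem}\label{lem-reg}
Let $U$ be a manifold, identified for each $j$ with an open subset of $X$. Suppose that the Calabi--Yau structures, dilated by factors at least $1$, converge smoothly on $U$. Let $L^j_t$, $t\in[t_0,t_1]$, be smooth properly immersed Lagrangian flows in $U$ with locally uniformly bounded area and $\sup|\theta_j|\to0$. Suppose that, at one fixed time, they converge as currents to a smooth properly embedded surface $\Sigma$ with multiplicity one.

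Then their area measures converge to that of $\Sigma$, uniformly in $t$. Moreover $L^j_t\to\Sigma$ smoothly, with multiplicity one, on compact subsets of $U\times(t_0,t_1]$.
\end{lem}

\begin{proof}
Let $\chi$ be a cutoff function on $U$. For $|\theta|\le1$, \eqref{basic} gives
\[
\frac d{dt}\int\chi^2\theta^2\le\int\big(-2\chi^2|H|^2+6\chi|\theta||d\chi||H|\big)\le-\int\chi^2|H|^2+9\int\theta^2|d\chi|^2 .
\]
Hence $\iint\chi^2|H|^2\to0$. The volume swept out by the flow in a compact set therefore tends to zero, so $L^j_t\to\Sigma$ as currents, uniformly in $t$. Testing against $\chi\Re\Omega$ and using $\cos\theta_j\to1$ gives convergence of the area measures.

Since $\Sigma$ is smooth, the localized Gaussian ratios at a small fixed scale are at most $1+\eps_0/2$ for large $j$. By monotonicity they are at most $1+\eps_0$ at all smaller scales. White's theorem bounds the curvature and its derivatives. Convergence of the measures then shows that $L^j_t$ is locally a single graph over $\Sigma$, tending to $\Sigma$ smoothly.
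\end{proof}

From now on $\gamma$ lies in a compact set $K\subset\C^*$, and $L_t$ is the flow from $L(\gamma,\eps)$. Constants may depend on $X,N,s_1,f,K$, but not on $\gamma$, $t$ or small $\eps$.

The surfaces $S_c$ are special Lagrangian and converge smoothly to $N$ near the support of $f$. The first variation of the phase therefore gives
\begin{equation}\label{initial}
\theta(\cdot,0)=\eps\,\Delta_{S_{\gamma\ell^2}}f+O(\eps^2).
\end{equation}
In $P$ the initial surface equals the minimal surface $S_{\gamma\ell^2}$, so all time derivatives of the flow vanish there at $t=0$. \emph{Inside $P$ we extend the flow to $t<0$ as a static flow.} The extension is a smooth Lagrangian MCF in $P$.

\section{Evolution of the phase along the Lagrangian MCF}\label{sec-phase}

We first show that the normalized phase does not see the node.

\begin{lem}\label{lem-heat}
Let $L_t^j$, $t\in[0,T]$, be smooth closed Lagrangian flows homologous to $N$. Suppose that $L_0^j\to N$ as currents and $|\theta_j|\le\delta_j\to0$. Then a subsequence of $\psi_j=\theta_j/\delta_j$ converges locally smoothly on $(N\setminus\{p\})\times(0,T]$ to a solution $\psi$ of the heat equation on $\tilde N$. For $t\in(0,T]$,
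\[
|\psi|\le1,\qquad\int_{\tilde N}\psi=0,\qquad \int_{L^j_t}\psi_j^2\to\int_{\tilde N}\psi^2 .
\]
If $L^j_0=L(\gamma_j,\eps_j)$ with $\eps_j\to0$, then $\theta_j/\eps_j\to\partial_tv$.
\end{lem}

\begin{proof}
The areas tend to $\Area(N)$ by \eqref{forms}. By Lemma \ref{lem-reg} the flows converge smoothly to $N$ away from $p$ for $t>0$, so no area concentrates at $p$. Interior parabolic estimates give a limit $\psi$ which solves the heat equation away from $p_\pm$. Points of a surface are removable for bounded solutions, as one sees with a logarithmic barrier. The integral statements follow from $|\psi_j|\le1$ and $\int\sin\theta_j=0$.

For $\chi\in C^\infty(X)$ we have
\[
\frac d{dt}\int\chi\psi_j=\int\big(-\nabla\chi\cdot\nabla\psi_j+\psi_j\,d\chi(H)-\chi\psi_j|H|^2\big).
\]
By \eqref{energy}, $\iint|\nabla\psi_j|^2\le C$ and $\iint|H|^2\to0$. So $\int\chi\psi_j$ changes by at most $C_\chi\sqrt t+o(1)$ on $[0,t]$. For the last assertion take $\delta_j=C\eps_j$. By \eqref{initial}, every limit of $\theta_j/\eps_j$ is a bounded solution with initial value $\Delta_{\tilde N}f$. It therefore equals $\partial_tv$.
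\end{proof}

As in \cite{HJ}, exponential decay follows from decay by a fixed factor on time intervals of fixed length.

\begin{lem}\label{lem-decay}
There are $C,\mu>0$ such that
\begin{equation}\label{decay}
|\theta|\le C\eps e^{-\mu t}\qquad\text{for }0\le t<T_*(\gamma,\eps).
\end{equation}
As $\eps\to0$, we have $L_t\to N$ uniformly in $\gamma$ and $t<T_*$. The convergence is in $C^1$, with multiplicity one and bounded curvature, on compact subsets of $X\setminus\{p\}$. It is smooth on compact subsets of $P\setminus\{p\}$.
\end{lem}

\begin{proof}
Let $\lambda_1>0$ be the first eigenvalue of $\tilde N$. Fix $t_1>1$ with
\[
C_0\Area(N)e^{-2\lambda_1(t_1-1)}<\tfrac14 .
\]
We claim that there is $\delta>0$ with the following property. If a smooth Lagrangian flow on $[0,t_1]$ is homologous to $N$, starts within flat distance $\delta$ of $N$, and has $|\theta|\le\delta$, then
\[
\sup|\theta(\cdot,t_1)|\le\tfrac12\sup|\theta(\cdot,0)|.
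\]
Otherwise apply Lemma \ref{lem-heat} to a sequence of counterexamples, with $\delta_j=\sup|\theta_j(\cdot,0)|$. The limit has mean zero, so $\int\psi^2\le\Area(N)e^{-2\lambda_1t}$. Then \eqref{meanvalue} gives $\sup\psi_j^2(\cdot,t_1)<1/4$ for large $j$, a contradiction.

By \eqref{energy}, the flat distance travelled in a time interval of length at most $t_1$ is at most $C\sup|\theta|$, with $\theta$ taken at the start of the interval. By induction, the claim applies on every interval $[kt_1,(k+1)t_1]\subset[0,T_*)$, and the total distance travelled is at most $C\eps$. With the maximum principle this proves \eqref{decay}, and uniform convergence to $N$ as currents.

Lemma \ref{lem-reg} gives smooth convergence in $P\setminus\{p\}$ at all times, because of the static extension. It also gives smooth convergence in $X\setminus\{p\}$ for $t\ge t_0$, for any fixed $t_0>0$. For small $t$, the surface $L_t$ lies within distance $C\sqrt t$ of $L_0$, so pseudolocality bounds its curvature on a given compact subset of $X\setminus\{p\}$. Together with convergence of the area measures, this gives the $C^1$ convergence.
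\end{proof}

\section{Stability of the Lagrangian MCF outside the neck}\label{sec-hess}

Call a point of $L_t$ in $\{|x|\le2r_0\}$ \emph{flat} if $|w|<|z|/10$ and its tangent plane is the graph of a real linear map of norm less than $1/10$ over the $z$-axis, or if the same holds with $z$ and $w$ exchanged. Define
\[
\rho(\gamma,\eps)=\sup\big(\{\ell\}\cup\{|x|:\ x\text{ is a non-flat point of }L_t\text{ for some }t<T_*\}\big).
\]
By Lemma \ref{lem-decay}, $\rho\to0$ as $\eps\to0$. The goal of this section is to prove $\rho\le C\ell$.

Over the annulus $\{\rho<|\zeta|\le2r_0\}$, each of the two kinds of flat points projects by a proper local diffeomorphism. There is one sheet near the outer boundary. Hence $L_t\cap\{\rho<|x|\le2r_0\}$ consists of two graphs
\[
w=h^+(z,t),\qquad z=h^-(w,t),\qquad |h^\pm|<|\zeta|/10,\quad |Dh^\pm|<1/10 .
\]
The form $\Re\Omega$ has a primitive of size $O(|x|)$ on $P$. Stokes' theorem and $\cos\theta\ge1/2$ give
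\begin{equation}\label{area}
\Area(L_t\cap\{|x|\le s\})\le Cs^2\qquad(\rho<s\le2r_0).
\end{equation}

Let $\theta^\pm(\zeta,t)$ be the phase on the two graphs, and define the potentials
\[
u^\pm(\zeta,t)=\int_0^t\theta^\pm(\zeta,t')\,dt' .
\]
The first identity in \eqref{forms} reads $d\theta^\pm=\pm\Re(\partial_th^\pm\,d\zeta)$. With \eqref{decay} we get
\begin{equation}\label{potential}
du^\pm=\pm\Re\big((h^\pm(\cdot,t)-h^\pm(\cdot,0))\,d\zeta\big),\qquad |u^\pm|\le C\eps .
\end{equation}
In particular the Hessians of $u^\pm$ are small outside radius $\rho$. For $\rho<s<r_0/4$ put
\[
c^\pm(s,t)=\frac1{2\pi i}\oint_{|\zeta|=s}h^\pm(\zeta,t)\,d\zeta .
\]

\begin{lem}\label{lem-ends}
Let $0\le t<T_*$, $\rho<s<r_0/4$, and let $|\zeta|$ and $r$ lie in $[2s,r_0/2]$. Then
\begin{gather}
|h^\pm(\zeta,t)-c^\pm(s,t)/\zeta|\le C\big(s^3|\zeta|^{-2}+\eps\big),\label{laurent}\\
|c^+(s,t)-c^-(s,t)|\le C\eps s^2,\label{equal}\\
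c^\pm(s,0)=\gamma\ell^2(1+O(s)),\qquad \Im c^\pm(s,t)=\Im c^\pm(s,0),\label{imag}\\
u^\pm(r,t)-u^\pm(2s,t)=\pm\Re\big(c^\pm(s,t)-c^\pm(s,0)\big)\log\frac r{2s}+O(s^2+\eps r).\label{log}
\end{gather}
Moreover, uniformly in $\gamma$ and $t$,
\begin{equation}\label{vanish}
c^\pm(s,t)/s^2\to0\qquad\text{if }s\to0\text{ and }s/\ell\to\infty .
\end{equation}
\end{lem}

\begin{proof}
\textbf{Estimate of $h^\pm$.} On the graphs, $\Psi=\pm\,\partial_{\bar\zeta}h^\pm\,d\zeta\wedge d\bar\zeta$. So \eqref{forms} gives $|\partial_{\bar\zeta}h^\pm|\le C\eps$. Near $|\zeta|=r_0$ the flow is uniformly smooth, and interior estimates give $|D\theta^\pm|\le C\eps e^{-\mu t}$. Also $|h^\pm(\cdot,0)|\le C\ell^2$ there. By \eqref{potential}, $|h^\pm|\le C\eps$ on that circle.

Apply the Cauchy--Pompeiu formula on $\{s\le|\xi|\le r_0\}$. The outer integral and the area integral are $O(\eps)$. The inner integral is
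\[
\frac1{2\pi i}\oint_{|\xi|=s}\frac{h^\pm(\xi,t)}{\zeta-\xi}\,d\xi=\frac{c^\pm(s,t)}\zeta+O(s^3|\zeta|^{-2}).
\]
This proves \eqref{laurent}. Integrating \eqref{potential} along the real segment $[2s,r]$ gives \eqref{log}.

\textbf{Estimate of $c^\pm$.} By Stokes' theorem, the integral of $\Psi=d(z\,dw)$ over $L_t\cap\{|x|\le s\}$ is $2\pi i(c^--c^+)$. So \eqref{equal} follows from \eqref{forms} and \eqref{area}. The first part of \eqref{imag} follows from the equation $zw\,e=\gamma\ell^2$. The second holds because $du^\pm$ has zero integral around $|\zeta|=s$.

Now take $r=r_0/2$ in \eqref{log} and use $|u^\pm|\le C\eps$. For small $s$,
\[
|c^\pm(s,t)|\le C\ell^2+C\,\frac{\eps+s^2}{\log(1/s)} .
\]
If $s\le\eps^{1/4}$, then $\eps/\log(1/s)\le4\ell^2$. Otherwise $\eps\le s^4$. In both cases \eqref{vanish} follows.
\end{proof}

Next we identify the blow-up limits. The description of a special Lagrangian with two planar ends as a conic is standard; see for instance \cite[Lemma 2.4]{YL}.

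\begin{lem}\label{lem-conic}
Let $\eps_j\to0$, $\gamma_j\in K$, $0\le t_j<T_*(\gamma_j,\eps_j)$ and $\rho_j<s_j\to0$. Suppose that $c^+(s_j,t_j)/s_j^2\to a$. Then $s_j^{-1}L^j_{t_j}$ converges to $\{zw=a\}$ with multiplicity one. The convergence is locally smooth in $\C^2$ if $a\ne0$, and in $\C^2\setminus\{0\}$ if $a=0$.
\end{lem}

\begin{proof}
By \eqref{area}, a subsequence converges to a locally integral cycle $\Sigma$ in $\C^2$. Since $\cos\theta_j\to1$ and mass is lower semicontinuous, $\Sigma$ is calibrated by the constant K\"ahler form $\Re\Omega_p$. By King's theorem \cite{K}, such a cycle is a sum of holomorphic curves with positive integer multiplicities.

We have $\eps_j/s_j\le\eps_j/\ell_j\to0$. By \eqref{laurent} and \eqref{equal}, outside a compact set $\Sigma$ consists of two graphs of multiplicity one, on which $zw=a+O(|x|^{-1})$. The maximum principle gives $zw=a$ on the whole support. Every component of this conic contains one of the two ends, so it occurs with multiplicity one. Now apply Lemma \ref{lem-reg} to the parabolic rescalings of the flows on $[t_j-s_j^2,t_j]$. The required area bounds are given by \eqref{area}.
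\end{proof}

\begin{thm}\label{thm-hess}
There is $R$ such that $\rho(\gamma,\eps)<R\ell$ for all $\gamma\in K$ and all small $\eps$.
\end{thm}

\begin{proof}
Otherwise there are $\eps_j\to0$ and $\gamma_j\in K$ with $\rho_j/\ell_j\to\infty$. Choose non-flat points $x_j$, at times $t_j\ge0$, with $\rho_j/2\le|x_j|\le\rho_j$. Put $s_j=2\rho_j$. By \eqref{vanish} and Lemma \ref{lem-conic}, the surfaces $s_j^{-1}L^j_{t_j}$ converge smoothly to the two axes away from the origin. So $x_j$ is flat for large $j$, a contradiction.
\end{proof}

\section{Long time existence and exponential convergence}\label{sec-long}

\subsection{Motion of the neck}
From now on $s=R\ell$. Define the neck parameter
\[
a_\eps(\gamma,t)=c^+(s,t)/\ell^2\qquad(0\le t<T_*(\gamma,\eps)).
\]
It is bounded by $R^2/10$. It is continuous in $(\gamma,t)$, because the flow depends smoothly on its initial data. By \eqref{imag},
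\begin{equation}\label{a0}
a_\eps(\gamma,0)=\gamma+o(1),\qquad \Im a_\eps(\gamma,t)=\Im\gamma+o(1).
\end{equation}

\begin{lem}\label{lem-graph}
Let $\eps_j\to0$, and suppose that $a_{\eps_j}(\gamma_j,t_j)\to a\ne0$. Let $a_j$ be any sequence tending to $a$. Then $\ell_j\sup|A|$ is bounded on $L^j_{t_j}$. For large $j$, the nearest point projection to $S_{a_j\ell_j^2}$ is well defined and smooth near $L^j_{t_j}$, and maps it diffeomorphically onto $S_{a_j\ell_j^2}$. In particular $L^j_{t_j}$ is embedded.
\end{lem}

\begin{proof}
Take any points $x_j\in L^j_{t_j}$, and put $d_j=\ell_j+\operatorname{dist}(x_j,p)$. After passing to a subsequence, there are three cases.
\begin{enumerate}
\item[(i)] If $d_j/\ell_j$ is bounded, rescale by $\ell_j^{-1}$. By Lemma \ref{lem-conic} the limit is $\{zw=a\}$.
\item[(ii)] If $d_j/\ell_j\to\infty$ and $d_j\to0$, rescale by $d_j^{-1}$. By \eqref{vanish} and Lemma \ref{lem-conic} the limit is $\{zw=0\}$, and $x_j$ stays away from the origin.
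\item[(iii)] If $d_j$ is bounded below, do not rescale. By Lemma \ref{lem-decay} the limit is $N$, and $x_j$ stays away from $p$.
\end{enumerate}
In each case the convergence near $x_j$ is in $C^1$, with multiplicity one and bounded curvature. By its defining equation, $S_{a_j\ell_j^2}$ converges smoothly there to the same surface. So the projection is smooth near $x_j$ and restricts to a local diffeomorphism on $L^j_{t_j}$.

The points $x_j$ were arbitrary. This gives the curvature bound, and shows that the projection is a covering map for large $j$. It has one sheet near a regular point of $N$, so it is a diffeomorphism.
\end{proof}

We now compute $a_\eps$. The neck need not be exact, so the integral of a Liouville form across it depends on how often the path of integration winds around it. We control this winding by continuity along a path of parameters.

\begin{thm}\label{thm-neck}
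Let $(\gamma(\tau),t(\tau))$, $\tau\in[0,1]$, be a continuous path in $\C^*\times[0,\infty]$ with $t(0)=0$ and
\[
\Gamma(\tau):=\gamma(\tau)+D(t(\tau))\ne0\qquad\text{for all }\tau.
\]
Let $\eps_j\to0$, and let $\gamma_j$ be continuous paths converging uniformly to $\gamma$. Suppose that $t(\tau)<T_*(\gamma_j(\tau),\eps_j)$ for $0\le\tau\le\tau_j$. Then
\[
\sup_{\tau\le\tau_j}\big|a_{\eps_j}(\gamma_j(\tau),t(\tau))-\Gamma(\tau)\big|\to0 .
\]
\end{thm}

\begin{proof}
Suppose not. The difference tends to zero at $\tau=0$, by \eqref{a0}. Pass to a subsequence and decrease $\tau_j$. We may then assume that the difference is at most $\delta$ on $[0,\tau_j]$ and equals $\delta$ at $\tau_j$, for some fixed $0<\delta<\min|\Gamma|/2$. We may also assume that $\tau_j\to\tau_*$ and that the neck parameter at $\tau_j$ tends to $a_*$. We will show that $a_*=\Gamma(\tau_*)$, which is a contradiction. We often omit the index $j$.

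\textbf{Estimate of the winding.} For $\tau\le\tau_j$ and $0\le t\le t(\tau)$, let $M(\tau,t)$ be the part in $\{|x|\le2s\}$ of the flow with parameter $\gamma_j(\tau)$ at time $t$. Its boundary consists of two graphs over circles. So these surfaces form a fibre bundle over a contractible base, and the fibre is an annulus. Choose a continuous family of arcs $\sigma(\tau,t)$ in $M(\tau,t)$, smooth in $t$, from the boundary point with $w=2s$ to the boundary point with $z=2s$. We arrange that $\arg z$ changes by at most $2\pi$ along $\sigma(0,0)$.

Consider first $t=t(\tau)$. The neck parameter $a$ stays in a fixed compact subset of $\C^*$. By Lemma \ref{lem-conic}, the annuli $\ell^{-1}M$ are $C^1$-close to $\{zw=a,\ |x|\le2R\}$, uniformly in $\tau$. In particular $z$ is a nonvanishing coordinate on $M$. The change of $\arg z$ along $\sigma$ is continuous in $\tau$. Modulo $2\pi$ it is minus the argument of $zw/\ell^2=a+o(1)$ at the initial point of the arc. Since $|a-\Gamma(\tau)|\le\delta$, it differs by a bounded amount from a continuous branch of $-\arg\Gamma(\tau)$. So it is bounded independently of $j$ and $\tau$. The same argument applies at $t=0$, with $\gamma$ in place of $\Gamma$.

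Thus $\sigma(\tau,0)$ and $\sigma(\tau,t(\tau))$ are homotopic in their annuli, with fixed endpoints, to arcs of length at most $C\ell$. The primitive $\lambda=\Re(z\,dw)$ of $\omega$ is closed on every Lagrangian. Hence
\begin{equation}\label{action}
\Big|\int_{\sigma(\tau,0)}\lambda\Big|+\Big|\int_{\sigma(\tau,t(\tau))}\lambda\Big|\le C\ell^2 .
\end{equation}

\textbf{Estimate of $u^+-u^-$.} Put $t_j=t(\tau_j)$. By \eqref{forms}, the symplectic area swept out by the arcs $\sigma(\tau_j,t)$, $0\le t\le t_j$, equals
\[
-\int_0^{t_j}\big(\theta^+(2s,t)-\theta^-(2s,t)\big)dt=u^-(2s,t_j)-u^+(2s,t_j).
\]
By Stokes' theorem this is the integral of $\lambda$ around the boundary of the swept region. One endpoint of the arcs moves with $w$ constant and contributes zero. The other moves with $z=2s$ and contributes $2s$ times the change of $\Re w$, which is $O(s^2)$. With \eqref{action} we obtain
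\[
|u^+(2s,t_j)-u^-(2s,t_j)|\le C\ell^2 .
\]
Fix a small $r>0$. By \eqref{log}, \eqref{equal} and \eqref{a0},
\[
u^+(r,t_j)-u^-(r,t_j)=2\ell^2\big(\Re(a_*-\gamma(\tau_*))+o(1)\big)\log\frac r{2s}+O(\ell^2+\eps r).
\]

Divide by $\eps$. We have $\ell^2/\eps\to0$ and $2\ell^2\log(r/2s)/\eps\to1$. By Lemma \ref{lem-heat}, \eqref{decay} and dominated convergence, $u^\pm(r,t_j)/\eps$ tends to the value of $v(\cdot,t(\tau_*))-f$ at the point $\zeta=r$ of the corresponding branch. This includes the case $t(\tau_*)=\infty$. Since $f=0$ on $P$, letting $j\to\infty$ and then $r\to0$ gives
\[
D(t(\tau_*))=\Re(a_*-\gamma(\tau_*)).
\]
Finally, $\Im a_*=\Im\gamma(\tau_*)$ by \eqref{a0}. So $a_*=\Gamma(\tau_*)$.
\end{proof}

\subsection{Exponential convergence}

\begin{proof}[Proof of Theorem \ref{thm-main}(1)]
Take any sequences $\eps_j\to0$, $\gamma_j\to\gamma$ in $K$, and $t_j\to t_*\in[0,T]$, with $t_j\le T$ and $t_j<T_*(\gamma_j,\eps_j)$. Apply Theorem \ref{thm-neck} to the path on which $\gamma$ is constant and $t$ increases from $0$ to $T$. It gives
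\[
a_{\eps_j}(\gamma_j,t_j)\to\gamma+D(t_*)\ne0 .
\]
So Lemma \ref{lem-graph} applies to every such sequence. It follows that, for small $\eps$, the surface $L_t$ is embedded and $|A|\le C/\ell$ whenever $\gamma\in K$, $t\le T$ and $t<T_*$. The curvature is unbounded at a finite singular time, so the flow is smooth up to time $T$.

Let $T=\infty$ and fix such an $\eps$. The curvature bound gives bounds on all derivatives of $A$, and hence of $\theta$, uniformly in time. Interpolation with \eqref{decay} shows that $H=J\nabla\theta$ and all its derivatives decay exponentially. So the flow converges exponentially in $C^\infty$ to a special Lagrangian immersion $L_\infty$.

Along any sequence $\eps_j\to0$ we can choose $t_j\to\infty$ so that the $C^2$ distance from $L^j_{t_j}$ to $L^j_\infty$ tends to zero after dilation by $\ell_j^{-1}$. The proof of Lemma \ref{lem-graph} then applies to $L^j_\infty$. Hence $L_\infty$ is embedded for small $\eps$. By \eqref{forms}, the flow is an exact isotopy of embedded Lagrangians, and for large $t$ the surface $L_t$ is the graph of an exact form over $L_\infty$. So $L_\infty$ is Hamiltonian isotopic to $L_0$.
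\end{proof}

\section{Finite time singularities}\label{sec-sing}

\subsection{The monodromy argument}

\begin{proof}[Proof of Theorem \ref{thm-main}(2)]
Suppose that there are $\eps_j\to0$ with $T_*(\gamma+ib,\eps_j)>T$ for all $|b|\le\eta$. Consider the rectangle $Q=[-\eta,\eta]\times[0,T]$. The surfaces $S_{(\gamma+ib)\ell_j^2}$ form a trivial bundle over $[-\eta,\eta]$. So the flows give a continuous family of immersions of one closed surface,
\[
F^j_q:\Sigma\to X,\qquad q=(b,t)\in Q .
\]

Put $\Gamma(q)=\gamma+D(t)+ib$. On the sides $t=0$ and $t=T$, its real part has opposite signs. On the other two sides its imaginary part is $\pm\eta$. Hence $\Gamma|_{\partial Q}$ is a loop in $\C^*$ with winding number $\pm1$.

Apply Theorem \ref{thm-neck} to the path that runs around $\partial Q$ from the corner $(-\eta,0)$. The neck parameters converge to $\Gamma$, uniformly on $\partial Q$. By Lemma \ref{lem-graph} and compactness of $\partial Q$, for large $j$ the composition of $F^j_q$ with nearest point projection is a diffeomorphism
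\[
\Sigma\to S_{\Gamma(q)\ell_j^2}\qquad\text{for every }q\in\partial Q .
\]
These diffeomorphisms depend continuously on $q$. They trivialize the family $S_c$ over a small loop which winds once around $c=0$. This contradicts \eqref{PL}.
\end{proof}

\subsection{The Thomas--Yau conjecture}

\begin{proof}[Proof of Theorem \ref{thm-TY}]
The orthogonal complement of $[\omega]$, $[\Re\Omega]$, $[\Im\Omega]$ is negative definite. So $Z(\beta)\ne0$, and the normalization $Z(\beta)>0$ is possible.

\textbf{The nodal curve.} By \eqref{generic}, the Picard group of $(X,I)$ is $\Z\beta$. Since $\beta$ has positive degree, Riemann--Roch gives $h^0(\beta)\ge2+\beta^2/2$. Every curve has class $k\beta$ with $k\ge1$, so every member of $|\beta|$ is reduced and irreducible.

If $\beta^2=0$, distinct members are disjoint. So $|\beta|$ is a base point free pencil of curves of arithmetic genus one, and it has a nodal member by assumption.

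If $\beta^2>0$, then $\beta$ is an ample generator of the Picard group. By Saint-Donat \cite{SD}, it is very ample when $\beta^2\ge4$. When $\beta^2=2$, it defines a double cover of $\mathbb P^2$ branched along a smooth sextic. In the first case a Lefschetz pencil has $24+3\beta^2$ singular members, each with exactly one ordinary node. In the second case the preimage of a general tangent line to the sextic has exactly one ordinary node.

In all cases we obtain an irreducible curve $N$ with one node $p$. A section $s_1$ with $s_1(p)\neq0$ exists because $|\beta|$ has no base points.

\textbf{The singular flow.} Fix $0<T<\delta$, and let $k_T$ be the heat kernel of $\tilde N$. The operator $e^{T\Delta}$ is injective on distributions. So $k_T(p_+,\cdot)-k_T(p_-,\cdot)$ is nonzero, with a fixed sign, on some open set away from $p_\pm$. We can therefore choose $f$, supported away from $p$, with $D(T)=-2$.

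Apply Theorem \ref{thm-main}(2) with $\gamma=1$ and $\eta=1$. For every small $\eps$ there is $b\in[-1,1]$ such that the flow of $L=L(1+ib,\eps)$ becomes singular by time $T$. By construction, $L$ is the image of a smooth connected embedded special Lagrangian under a Hamiltonian diffeomorphism. By \eqref{initial}, $|\theta|<\min(\delta,\pi/3)$ for small $\eps$.

\textbf{Flow stability.} Suppose that $L$ is Hamiltonian isotopic to a graded connected sum $L_1\#L_2$, pointwise or relative. Then $[L_1]+[L_2]=\beta$. Both summands are Lagrangian, so \eqref{generic} gives $[L_i]=k_i\beta$, with nonzero integers $k_1+k_2=1$. One of them is at most $-1$ and the other is at least $2$. The summand with $k_i<0$ has phase an odd multiple of $\pi$, so (a) holds. Finally,
\[
\Area(L)\le2\int_L\cos\theta\,dA=2Z(\beta)<3Z(\beta)\le|Z(L_1)|+|Z(L_2)|,
\]
so (b) holds.
\end{proof}

\begin{rem}
Summands with $Z(L_i)=0$ have no phase, and here they also cannot occur among connected embedded graded Lagrangians. Such a summand would be null-homologous by \eqref{generic}, and hence a torus. Entov--Verbitsky \cite{EV} proved that a Maslov-zero Lagrangian torus in a K\"ahler K3 surface has nonzero homology class.
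\end{rem}

\begin{rem}
The hypotheses of Theorem \ref{thm-TY} can be met for every primitive $\beta$ with $\beta^2\ge0$, and so in every positive genus. A very general class of positive square in $\beta^\perp$ satisfies \eqref{generic}. It is orthogonal to no $(-2)$-class, so it is a K\"ahler class on some K3 surface by surjectivity of the period map \cite{Huy}. For $\beta^2=0$, start with an elliptic K3 surface $(X,I)$ with a nodal fibre. The nodal fibre persists under small deformations which keep the fibre class of type $(1,1)$. For a very general such deformation, $\omega=\Re\Psi$ satisfies \eqref{generic}.
\end{rem}

\end{document}
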